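\documentclass[11pt, a4paper]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\irr}{\mathrm{irr}}

\title[A linear rank bound for canonical representations]{A linear rank bound for canonical representations of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that a representation of a genus $g$ surface group has finite image if its rank is at most $(g+3)/4$ and its conjugacy class has finite orbit under the mapping class group. This replaces the bound $\sqrt{g+1}$ of Landesman--Litt by one of optimal order. The main step holds in every rank: a linear representation of a mapping class group of genus at least four has finite image as soon as it has finite image on a subsurface of genus three. Finally, we deduce a linear rank bound for local systems of geometric origin on very general curves, and a case of the Putman--Wieland conjecture.
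\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a compact, connected, oriented surface of genus $g$, possibly with boundary. A representation $\rho:\pi_1(\Sigma)\rightarrow \GL_r(\C)$ is \emph{canonical}, or MCG-finite, if its conjugacy class has finite orbit under the mapping class group $\Mod(\Sigma)$. Representations with finite image are canonical, and so are the monodromies of families of varieties over a very general curve. The Kodaira--Parshin construction and quantum topology \cite{KS16}, \cite{BKMS18} give semisimple examples with infinite image, whose rank is exponential in $g$.

In rank two, canonical representations were classified by Biswas--Gupta--Mj--Whang \cite{BGMW22}. In general, Landesman--Litt \cite{LL24a} proved that a canonical representation of rank $r<\sqrt{g+1}$ has finite image, and this is the best bound known to us. On the other side, the action of $\pi_1(\Sigma)$ by translations on the first homology of the closed surface is canonical, has infinite image, and has rank $2g+1$. Landesman--Litt \cite[\S 10]{LL24a} raise the problem of locating the true threshold. Our main theorem determines its order of growth.

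\begin{theorem}\label{main}
Let $\Sigma$ have genus $g$ and any number of boundary components. If $g\geq 4r-3$, then every canonical representation $\rho:\pi_1(\Sigma)\rightarrow\GL_r(\C)$ has finite image.
\end{theorem}

Thus the least rank of a canonical representation with infinite image lies between $(g+3)/4$ and $2g+1$. We do not determine its exact value. The hypothesis in \cite{LL24a} reads $g\geq r^2$, so Theorem \ref{main} is stronger for every $r\geq 4$.

The theorem has the following consequence in algebraic geometry, where the previous bound was $r<2\sqrt{g+1}$ \cite{LL24b}.

\begin{corollary}\label{geometric}
Let $(C,x_1,\dots,x_n)$ be a very general pointed curve of genus $g\geq 2$. A local system of geometric origin on $C\setminus\{x_1,\dots,x_n\}$ of rank at most $(g+3)/4$ has finite monodromy. In particular, a non-isotrivial abelian scheme over this curve has relative dimension greater than $(g+3)/8$.
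\end{corollary}

Theorem \ref{main} rests on two results in which the rank plays no role. The first concerns the mapping class group itself.

\begin{theorem}\label{detect}
Let $\Sigma$ have genus $g\geq 4$, and let $Y\subset\Sigma$ be a subsurface of genus three with one boundary component. If $R:\Mod(\Sigma)\rightarrow\GL_N(\C)$ is a representation and $R(\Mod(Y))$ is finite, then $R$ has finite image.
\end{theorem}

For the second, place the base point $*$ on the boundary of $\Sigma$. Then $\Mod(\Sigma)$ acts on homomorphisms out of $\pi_1(\Sigma,*)$, and not only on their conjugacy classes.

\begin{theorem}\label{framed}
Let $\Sigma$ have genus $g\geq 4$ and let $*\in\partial\Sigma$. A homomorphism $\rho:\pi_1(\Sigma,*)\rightarrow\GL_r(\C)$ with finite $\Mod(\Sigma)$-orbit has finite image.
\end{theorem}

The analogue for a marked point on a closed surface is due to Biswas--Koberda--Mj--Santharoubane \cite{BKMS18}. In that setting all inner automorphisms are mapping classes, which is false here. Theorem \ref{framed} also gives a case of the Putman--Wieland conjecture \cite{PW13} with no bound on the dimension (Corollary \ref{PW}).

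Our approach has a parallel in Sanders' proof \cite{San18} that the holonomy map on the space of marked opers is an immersion. One fixes the flat bundle, moves the Riemann surface, and asks whether a holomorphic flag can follow. The Atiyah sequence gives an obstruction, which does not vanish because the second fundamental form of the flag is non-degenerate. Applied to other flags, this obstruction also underlies \cite{BHH16} and \cite{LL24b}. It lives in the cohomology of a bundle of rank about $r^2$, which is the source of the square root in the earlier bounds.

We ask the same question about a Hodge filtration, but we keep only its determinant line, and we move the curve along the boundary of moduli space. The obstruction is then the Atiyah class of a line bundle near the diagonal of $C\times C$, and it does not see the rank. It is the obstruction by which Keel \cite{Kee99} showed that the relative dualizing sheaf of the universal curve is not semiample in characteristic zero. We use it to show that the second fundamental form vanishes.

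The passage from Hodge theory to finiteness follows the pattern of \cite{Sim92}, \cite{GS92}, \cite{BKT13} and \cite{LL24a}. Orbifold compactifications of moduli space were studied with related tools by Eyssidieux--Funar \cite{EF21}. The rank enters only at the end, through linear algebra.

\subsection{Conventions and content}
Mapping classes fix the boundary pointwise. We write $\Mod_{g,n}$ for the pure mapping class group of a closed surface with $n$ marked points, which is the fundamental group of the stack $\mathcal{M}_{g,n}$. Standard facts about these groups may be found in \cite{FM12}. A $p$-adic field is a finite extension of some $\Q_p$. Variations of Hodge structure are always polarized, and $[a,b]=aba^{-1}b^{-1}$ in a group.

\subsection{Roadmap}
Section \ref{prelim} states the results we quote. In Section \ref{obstruction}, we compute the Atiyah class obstruction and obtain a vanishing criterion for divisor classes. Section \ref{mcg} uses this criterion to prove Theorems \ref{detect} and \ref{framed}. In Section \ref{canonical}, we deduce Theorem \ref{main} and Corollary \ref{geometric}.

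\section{Moduli and Hodge theory preliminaries}\label{prelim}

\subsection{Divisors on the moduli space of stable curves}
Let $g\geq 4$, $n\geq 2$ and $P=\{1,\dots,n\}$. Write $\delta_{i,I}=\delta_{g-i,P\setminus I}$ for the boundary class on the stack $\Mbar_{g,n}$ whose node cuts off genus $i$ and the points of $I$. We use the convention $\delta_{0,\{p\}}=-\psi_p$. By \cite{AC87}, every $L\in\mathrm{Pic}(\Mbar_{g,n})\otimes\Q$ is uniquely of the form
\begin{equation}\label{class}
L=a\lambda-b_{\irr}\delta_{\irr}-\sum b_{i,I}\delta_{i,I},
\end{equation}
where each class occurs once and $b_{i,I}=b_{g-i,P\setminus I}$.

\begin{theorem}[{\cite[Theorem 2.1]{GKM02}}]\label{F}
If $L$ is nef, then:
\begin{enumerate}
\item $a-12b_{\irr}+b_{1,\emptyset}\geq 0$ and $b_{\irr}\geq 0$.
\item $b_{i,I}\geq 0$ for $0\leq i\leq g-2$.
\item $2b_{\irr}\geq b_{i,I}$ for $1\leq i\leq g-1$.
\item $b_{0,I}+b_{0,J}\geq b_{0,I\cup J}$ for disjoint non-empty $I,J\subset P$.
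\end{enumerate}
\end{theorem}

\subsection{Variations of Hodge structure}
Let $D$ be a normal crossing divisor in a complex manifold $X$. Let $\mathbb{V}$ be a real variation of Hodge structure on $X\setminus D$ with unipotent local monodromy. By \cite{Sch73}, \cite{CKS86}, the Hodge filtration extends to sub-bundles $F^q$ of Deligne's canonical extension, compatibly with pull-back and tensor operations. The variation itself extends across any component of $D$ with trivial local monodromy.

The \emph{Griffiths line bundle} is $\mathcal{L}=\bigotimes_q\det F^q$. It is the smallest piece of the extended Hodge filtration of $\mathbb{V}'=\bigotimes_q\bigwedge^{\mathrm{rk}F^q}\mathbb{V}$.

\begin{theorem}[\cite{Sch73}, \cite{CKS86}, \cite{FF19}]\label{griffiths}
In this situation:
\begin{enumerate}
\item If $X$ is projective, then $\mathcal{L}$ is nef. If it is numerically trivial, then the second fundamental form of the Hodge filtration vanishes, and $\mathbb{V}$ is unitary.
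\item Suppose $D$ is smooth and connected, and let $W$ be the monodromy weight filtration of $\mathbb{V}'$ along $D$. Then $\mathcal{L}|_D$ is isomorphic to a holomorphic sub-bundle of one of the flat bundles $\mathrm{Gr}^W_k\mathbb{V}'$ on $D$.
\end{enumerate}
\end{theorem}

Part (1) is the semipositivity theorem of Griffiths, Fujita and Kawamata. Part (2) holds because the limit mixed Hodge structures have constant Hodge numbers along $D$, so that the line $\mathcal{L}$ has the same weight at every point.

\begin{theorem}[Simpson, Mochizuki]\label{deform}
Let $X$ be a smooth connected quasi-projective variety. Let $Z_\alpha\rightarrow X$ be finitely many morphisms from smooth connected projective varieties, and let $Q$ be the quotient of $\pi_1(X)$ by the normal closure of the images of the groups $\pi_1(Z_\alpha)$. Then every connected component of the $\GL_N(\C)$-character variety of $Q$ contains the monodromy of a complex variation of Hodge structure on $X$.
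\end{theorem}

\textbf{Remark:} Without the $Z_\alpha$, this is \cite[Theorem 3]{Sim92} and \cite[Theorem 10.5]{Moc06}. The deformation constructed there is obtained by rescaling the Higgs field of the tame harmonic bundle of a semisimple representation, and passing to limits. It stays in the character variety of $Q$. Indeed, a harmonic bundle pulls back to a harmonic bundle on the compact manifold $Z_\alpha$. The pull-back has trivial monodromy exactly when its Higgs bundle is $(\mathcal{O}^N,0)$, and rescaling preserves this condition. Limits preserve it because the character variety of $Q$ is closed in that of $\pi_1(X)$.

\subsection{Non-archimedean representations}
The next result comes from harmonic maps to buildings \cite{GS92}.

\begin{theorem}[Katzarkov, Zuo; see {\cite[Proposition 1.4.7]{Eys04}}]\label{KZ}
Let $X$ be a smooth connected projective variety, and $\sigma$ a semisimple representation of $\pi_1(X)$ over a $p$-adic field. There is a morphism $s$ from $X$ to a projective variety with the following property. For every morphism $f:Z\rightarrow X$ from a smooth connected projective variety, $s\circ f$ is constant if and only if $f^*\sigma$ is bounded.
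\end{theorem}

We will pair it with a standard finiteness criterion.

\begin{proposition}\label{kronecker}
Let $G\subset\GL_N(\C)$ be finitely generated, and let $k$ be the field generated by its matrix entries. Suppose $G$ is bounded under every embedding of $k$ in a $p$-adic field. Then the eigenvalues of the elements of $G$ are algebraic integers. If moreover every $\mathrm{Aut}(\C)$-conjugate of $G$ is unitary, then $G$ is finite.
\end{proposition}

\begin{proof}
If an eigenvalue $t$ is not an algebraic integer, then the finitely generated field $k(t)$ embeds in a $p$-adic field with $|t|>1$. This proves the first claim. Under the further hypothesis, all eigenvalues are roots of unity by Kronecker's theorem. Since $G$ is unitary, it is a torsion group, and it is finite by Schur's theorem.
\end{proof}

\section{The Atiyah class obstruction}\label{obstruction}

Throughout this section, $g\geq 4$ and $n\geq 2$.

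\subsection{Two families of stable curves}\label{families}
The boundary of the Satake compactification of $\mathcal{M}_3$ has codimension two. Hence there is a smooth non-isotrivial family $Z\rightarrow B$ of genus three curves over a smooth projective curve, and its Hodge class $\lambda_B$ has positive degree. Given $z\in Z$, attach the fiber through $z$, at the point $z$, to a fixed smooth curve of genus $g-3$ carrying all the marked points. This defines
\[
\iota: Z\rightarrow\Mbar_{g,n}.
\]
We have $\iota^*\lambda=\lambda_B$ and $\iota^*\delta_{3,\emptyset}=-\omega_{Z/B}$. The other classes in \eqref{class} pull back to zero.

Next, fix a smooth curve $C$ of genus three and $p\in P$. The surface $C\times C$ parameterizes stable curves $(C,x,y)$. Over the diagonal $\Delta$, the points $x$ and $y$ lie on a rational component. Label $x$ by $p$, and attach $y$ to a fixed smooth curve of genus $g-3$ carrying the other marked points. This defines
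\[
j_p:C\times C\rightarrow\Mbar_{g,n}.
\]
Its image lies in $\delta_{3,\{p\}}$. The only other boundary divisor it meets is $\delta_{3,\emptyset}$, along $\Delta$. We have $j_p^*\lambda=0$, $j_p^*\psi_q=0$ for $q\neq p$, and
\begin{equation}\label{psi}
j_p^*\psi_p=\mathrm{pr}_1^*K_C+\Delta.
\end{equation}
The class \eqref{psi} has degree $5$ on $C\times\{y\}$, degree $1$ on $\{x\}\times C$, and degree $0$ on $\Delta$.

\subsection{A vanishing criterion}
The following is a numerical form of Keel's argument \cite[\S 3]{Kee99}.

\begin{proposition}\label{keel}
Let $\mathcal{L}$ be a line bundle on $C\times C$ which is holomorphically trivial on an analytic neighborhood of $\Delta$. Then its degrees $d_1$ on $C\times\{y\}$ and $d_2$ on $\{x\}\times C$ are equal.
\end{proposition}

\begin{proof}
Let $\mu_1,\mu_2$ be the two pull-backs of an area form of total mass one. By the K\"unneth formula, $c_1(\mathcal{L})$ is represented by a real form
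\[
d_1\mu_1+d_2\mu_2+\beta+\overline{\beta},
\]
where $\beta$ is a sum of forms $\mathrm{pr}_1^*\alpha\wedge\mathrm{pr}_2^*\overline{\alpha'}$ with $\alpha,\alpha'$ holomorphic. Up to a constant, its Dolbeault class is the Atiyah class of $\mathcal{L}$, which vanishes near $\Delta$.

The cotangent bundle splits holomorphically as $\mathrm{pr}_1^*K_C\oplus\mathrm{pr}_2^*K_C$. Hence the two components $d_1\mu_1+\beta$ and $d_2\mu_2+\overline{\beta}$ are separately $\overline{\partial}$-exact near $\Delta$. Integrating them over $\Delta$ gives
\[
d_1=-\int_\Delta\beta,\qquad d_2=-\overline{\int_\Delta\beta}.
\]
Since $d_1$ is real, $d_1=d_2$.
\end{proof}

\begin{theorem}\label{vanishing}
Let $L\in\mathrm{Pic}(\Mbar_{g,n})\otimes\Q$ be nef, and suppose $\iota^*L$ is numerically trivial. Assume one of the following.
\begin{enumerate}
\item[(a)] For each $p$, a positive multiple of $j_p^*L$ is trivial near $\Delta$.
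\item[(b)] $L$ is semiample.
\end{enumerate}
Then $L=0$.
\end{theorem}

\begin{proof}
We have $\iota^*L=a\lambda_B+b_{3,\emptyset}\,\omega_{Z/B}$. Restricting to a fiber gives $b_{3,\emptyset}=0$, and then $a=0$.

By Theorem \ref{F}, $0\leq 12b_{\irr}\leq b_{1,\emptyset}\leq 2b_{\irr}$, so $b_{\irr}=0$. Parts (2) and (3) of that theorem, with the symmetry $b_{i,I}=b_{g-i,P\setminus I}$, now give $b_{i,I}=0$ for $1\leq i\leq g-1$. As $g\geq 4$, this includes $i=3$. Therefore
\[
j_p^*L=b_{0,\{p\}}\,(\mathrm{pr}_1^*K_C+\Delta).
\]
This class has degree zero on $\Delta$. In case (b), the morphism defined by a multiple of $L$ therefore contracts $\Delta$, and so (a) holds.

By (a) and Proposition \ref{keel}, $5b_{0,\{p\}}=b_{0,\{p\}}$. Hence $b_{0,\{p\}}=0$ for all $p$. Finally, $0\leq b_{0,I}\leq\sum_{p\in I}b_{0,\{p\}}=0$ by parts (2) and (4) of Theorem \ref{F}.
\end{proof}

\section{Linear representations of mapping class groups}\label{mcg}

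\subsection{Admissible homomorphisms}
We keep $g\geq 4$ and $n\geq 2$ until Section \ref{proofs}. The pull-back by $\iota$ of the normal bundle of $\delta_{3,\emptyset}$ is the vertical tangent bundle of $Z$. Let $\Lambda\subset\Mod_{g,n}$ be the image of the fundamental group of the complement of its zero section.

The group $\Lambda$ is supported on an unmarked subsurface $Y$ of genus three with one boundary component. It contains the disk-pushing subgroup $\Pi$ of $\Mod(Y)$, which is the fundamental group of the unit tangent bundle of a fiber of $Z$. In particular, it contains the twist about $\partial Y$.

\begin{definition}
A homomorphism $\sigma$ from a finite index subgroup $\Gamma<\Mod_{g,n}$ to a group is \emph{admissible} if $\sigma(\Gamma\cap\phi\Lambda\phi^{-1})$ is finite for every $\phi\in\Mod_{g,n}$. It is \emph{twist-finite} if it kills a non-zero power of every Dehn twist.
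\end{definition}

Both properties pass to subgroups of finite index. If $\sigma$ is an admissible representation, then the induced representation of $\Mod_{g,n}$ has finite image on $\Lambda$.

The next fact is well known (compare \cite{Bri10}).

\begin{proposition}\label{qu}
In any complex representation of a finite index subgroup $\Gamma$, the powers of Dehn twists lying in $\Gamma$ are quasi-unipotent.
\end{proposition}

\begin{proof}
Inducing, we may take $\Gamma=\Mod_{g,n}$. Any simple closed curve is a boundary component of a subsurface of genus at least two. The mapping class group of this subsurface has finite abelianization, and it contains the twist as a central element. It therefore preserves each generalized eigenspace of the twist, and its determinant there has finite order.
\end{proof}

In the proofs below, we may shrink $\Gamma$. We always arrange that it is normal and contained in the level three subgroup. It then defines a smooth quasi-projective cover $M$ of $\mathcal{M}_{g,n}$. We use the following notation.
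\begin{itemize}
\item $\overline{M}$ is the normalization in $M$ of the coarse space of $\Mbar_{g,n}$.
\item $U\subset\overline{M}$ is the union of $M$ and the preimage of the open stratum of $\delta_{3,\emptyset}$. It is smooth.
\item $\widetilde{M}\rightarrow\overline{M}$ is a projective resolution which is an isomorphism over the smooth locus.
\item The $Z_\alpha$ are the components of the reduced fiber product of $Z$ and $U$ over $\Mbar_{g,n}$. They are finite \'etale covers of $Z$.
\item $Q$ and $\widetilde{Q}$ are the quotients of $\pi_1(U)$ and $\pi_1(\widetilde{M})$ by the normal closure of the groups $\pi_1(Z_\alpha)$.
\end{itemize}
There are surjections $\Gamma\rightarrow Q\rightarrow\widetilde{Q}$.

\begin{proposition}\label{dictionary}
The map $\Gamma\rightarrow Q$ is admissible, and $\Gamma\rightarrow\widetilde{Q}$ is admissible and twist-finite. Conversely, an admissible representation $\sigma$ with torsion-free image factors through $Q$. If $\sigma$ is also twist-finite, then it extends to a local system on $\overline{M}$ and factors through $\widetilde{Q}$.
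\end{proposition}

\begin{proof}
Pull back the cover $M\rightarrow\mathcal{M}_{g,n}$ to the punctured normal bundle over $Z$. The components of the pull-back are punctured disk bundles over the $Z_\alpha$. Up to conjugacy, their fundamental groups map onto the groups $\Gamma\cap\phi\Lambda\phi^{-1}$. So these groups contain the loops around $U\setminus M$, and their images in $\pi_1(U)$ are those of the groups $\pi_1(Z_\alpha)$. Thus $Q$ is the quotient of $\Gamma$ by their normal closure, which proves the claims about $Q$.

Every Dehn twist has a power which is a loop around a boundary divisor of $\overline{M}$, and this loop is trivial in $\widetilde{M}$. Finally, the local fundamental group of $M$ at a point of $\overline{M}$ is, up to finite index, generated by commuting powers of twists. A twist-finite $\sigma$ with torsion-free image is trivial on this group, and so it extends over the normal variety $\overline{M}$.
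\end{proof}

\subsection{Vanishing of the second fundamental form}

\begin{proposition}\label{unitary}
A complex variation of Hodge structure on $M$ with admissible monodromy is unitary.
\end{proposition}

\begin{proof}
Add the conjugate variation and take the direct image to $\mathcal{M}_{g,n}$. We obtain a real variation $\mathbb{V}$ on which $\Lambda$ acts through a finite group. It suffices to show that $\mathbb{V}$ is unitary.

By Proposition \ref{qu}, there is $m\geq 1$ such that the $m$-th power of every twist acts unipotently. Let $\mathcal{X}\rightarrow\Mbar_{g,n}$ be the orbifold obtained by extracting an $m$-th root of each node-smoothing parameter. It has the same coarse space as $\Mbar_{g,n}$, and in its charts $\mathbb{V}$ has unipotent local monodromy. The Griffiths bundle $\mathcal{L}$ on $\mathcal{X}$ thus defines a class $L\in\mathrm{Pic}(\Mbar_{g,n})\otimes\Q$.

Apply Theorem \ref{griffiths}(1) on a projective manifold mapping onto $\mathcal{X}$, with simple normal crossing boundary. We see that $L$ is nef, and that it is enough to prove $L=0$. We check the hypotheses of Theorem \ref{vanishing}.

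The $m$-th power of the twist about $\partial Y$ acts unipotently and with finite order, hence trivially. So $\mathbb{V}$ extends across the divisor of $\mathcal{X}$ lying over $\delta_{3,\emptyset}$. Over $Z$, its monodromy is the finite image of $\Lambda$. After a finite cover, $\iota^*\mathcal{L}$ is therefore a sub-bundle of a trivial bundle, and it has non-positive degree on every curve. As $L$ is nef, $\iota^*L$ is numerically trivial.

Now fix $p$, and let $\mathcal{S}$ be the reduced pull-back of $\mathcal{X}$ to $C\times C$ under $j_p$. Near the image of $j_p$, the only singularity of $\mathbb{V}$ is the smooth divisor over $\delta_{3,\{p\}}$. By Theorem \ref{griffiths}(2), $\mathcal{L}|_{\mathcal{S}}$ is a sub-bundle of a flat bundle $E=\mathrm{Gr}^W_k\mathbb{V}'$.

We claim that $E$ has finite monodromy over a tubular neighborhood of $\Delta$. A curve parameterized by $\Delta$ has two nodes. The first joins a moving point of $C$ to the rational component. The second joins the rational component to the fixed curve. The two smoothing parameters thus give a torus bundle over $\Delta$ which is the product of the unit tangent bundle of $C$ and a circle. Up to conjugacy, its fundamental group acts on $\mathbb{V}$ through $\Pi\times\langle T\rangle$, where $T$ is the twist at the second node. The group $\Pi\subset\Lambda$ acts through a finite group, and $T^m$ acts trivially on the graded pieces of its weight filtration. This proves the claim.

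Pass to a finite Galois cover of this neighborhood on which $E$ is trivial. There $\mathcal{L}$ is the pull-back of $\mathcal{O}(-1)$ by a holomorphic map to a projective space. Since $\mathcal{L}$ is nef, this map is constant on each connected component of the compact preimage of $\Delta$. So $\mathcal{L}$ has a nowhere vanishing holomorphic section near that preimage. A power of the product of its Galois translates descends to $C\times C$, and it trivializes a multiple of $j_p^*L$ near $\Delta$.

Theorem \ref{vanishing}(a) now gives $L=0$.
\end{proof}

\begin{proposition}\label{bounded}
A semisimple, admissible and twist-finite representation $\sigma$ over a $p$-adic field is bounded.
\end{proposition}

\begin{proof}
By Selberg's lemma, we may assume that $\sigma$ has torsion-free image. By Proposition \ref{dictionary}, it extends to $\overline{M}$ and is trivial on every $Z_\alpha$. Let $s$ be the morphism given by Theorem \ref{KZ} on $\widetilde{M}$. It contracts the fibers of $\widetilde{M}\rightarrow\overline{M}$, so it descends to $\overline{M}$. It also contracts every $Z_\alpha$.

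Let $H$ be the pull-back under $s$ of an ample class. The sum of the translates of $H$ under $\Mod_{g,n}/\Gamma$ descends to a semiample class $L$ on $\Mbar_{g,n}$, and $\iota^*L$ is numerically trivial. By Theorem \ref{vanishing}(b), $L=0$. Each translate of $H$ is nef, so $H$ is numerically trivial. Hence $s$ is constant, and $\sigma$ is bounded.
\end{proof}

\begin{corollary}\label{abelian}
Every admissible homomorphism $\chi:\Gamma\rightarrow\mathbb{Z}$ is zero.
\end{corollary}

\begin{proof}
The character $2^{\chi}:\Gamma\rightarrow\Q^*$ is admissible. It is twist-finite by Proposition \ref{qu}. By Proposition \ref{bounded}, it is bounded in $\Q_2^*$.
\end{proof}

\begin{theorem}\label{admissible finite}
Every admissible representation $\sigma:\Gamma\rightarrow\GL_N(\C)$ has finite image.
\end{theorem}

\begin{proof}
We treat three cases of increasing generality. In each, we may assume that the image is torsion-free.

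\emph{Case 1: $\sigma$ is semisimple and twist-finite.} Then $\sigma$ factors through $\widetilde{Q}$. By Propositions \ref{dictionary}, \ref{bounded} and \ref{kronecker}, the traces of every semisimple representation of $\widetilde{Q}$ are algebraic integers. So the character variety of $\widetilde{Q}$ in rank $N$ is countable, hence finite. By Theorem \ref{deform}, each of its points is a variation of Hodge structure, and is therefore unitary by Proposition \ref{unitary}. This applies to all $\mathrm{Aut}(\C)$-conjugates of $\sigma$. Proposition \ref{kronecker} shows that $\sigma$ has finite image.

\emph{Case 2: $\sigma$ is semisimple.} Then $\sigma$ factors through $Q$. By Theorem \ref{deform}, its connected component in the character variety of $Q$ contains a variation of Hodge structure $\sigma_0$. This is unitary by Proposition \ref{unitary}. A quasi-unipotent unitary matrix has finite order, so $\sigma_0$ is twist-finite by Proposition \ref{qu}. By Case 1, its kernel $Q_0<Q$ has finite index.

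Corollary \ref{abelian} gives $H^1(Q_0,\C)=0$, and therefore $H^1(Q,\mathrm{ad}\,\sigma_0)=0$. So $\sigma_0$ is an isolated point of the character variety of $Q$. Hence $\sigma\simeq\sigma_0$.

\emph{Case 3: $\sigma$ is arbitrary.} By Case 2, its semisimplification has finite image. So $\sigma$ is unipotent after shrinking $\Gamma$. A non-trivial finitely generated unipotent group surjects onto $\mathbb{Z}$, which Corollary \ref{abelian} excludes.
\end{proof}

\subsection{Finiteness in arbitrary rank}\label{proofs}

\begin{proof}[Proof of Theorem \ref{detect}]
Let $G$ be the Zariski closure of the image of $R$, and let $\overline{R}$ be the induced homomorphism to the linear group $G/Z(G)$. Boundary twists are central, so $\overline{R}$ factors through $\Mod_{g,n}$, where $n$ is the number of boundary components. Pulling back along a forgetful map, we may assume $n\geq 2$.

Since $\Lambda$ is conjugate into $\Mod(Y)$, the representation $\overline{R}$ is admissible. It has finite image by Theorem \ref{admissible finite}. So the center of the image of $R$ has finite index, and by a theorem of Schur its commutator subgroup is finite. As $\Mod(\Sigma)$ is perfect, $R$ has finite image.
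\end{proof}

\begin{proof}[Proof of Theorem \ref{framed}]
Write $\pi=\pi_1(\Sigma,*)$, and let $O$ be the orbit of $\rho$. The group $\pi\rtimes\Mod(\Sigma)$ acts on the finite-dimensional space of functions $v:O\rightarrow\C^r$ by
\[
(\gamma v)(\sigma)=\sigma(\gamma)v(\sigma),\qquad (\phi v)(\sigma)=v(\sigma\circ\phi).
\]
The factor $\Mod(\Sigma)$ acts through a finite group.

Let $x$ be a point in a collar of the boundary component containing $*$. The Birman exact sequence is split by the mapping classes supported outside this collar, so $\Mod(\Sigma,x)\simeq\pi\rtimes\Mod(\Sigma)$. This group is a quotient of $\Mod(\Sigma')$, where $\Sigma'$ is the complement of a small disk around $x$.

We obtain a representation of $\Mod(\Sigma')$ with finite image on a genus three subsurface outside the collar. By Theorem \ref{detect}, it has finite image. Its restriction to $\pi$ contains $\rho$.
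\end{proof}

The Putman--Wieland conjecture \cite{PW13} predicts that, in genus at least three, the first homology of a finite branched cover has no non-zero vector with finite orbit under the liftable mapping classes. For isotypic components of dimension less than $g$ this is proved in \cite{LL24a}. We replace the bound on the dimension by a condition at one branch point.

\begin{corollary}\label{PW}
Let $\Sigma$ have genus $g\geq 4$, and let $\partial\in\pi=\pi_1(\Sigma,*)$ be the boundary loop through $*$. Let $\rho:\pi\rightarrow\GL(V)$ be a complex representation with finite image, such that $\rho(\partial)$ fixes no non-zero vector. Then no non-zero class in $H^1(\pi,V)$ has finite orbit under the stabilizer of $\rho$ in $\Mod(\Sigma)$.
\end{corollary}

\begin{proof}
Since $\rho(\partial)-1$ is invertible, each class contains a unique cocycle $u$ with $u(\partial)=0$. Mapping classes fix $\partial$. So if the class has finite orbit, then so does the homomorphism $(u,\rho):\pi\rightarrow V\rtimes\GL(V)$. By Theorem \ref{framed} its image is finite. It therefore fixes a point of $V$, and $u$ is a coboundary.
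\end{proof}

\section{Canonical representations}\label{canonical}

To apply Theorem \ref{framed}, we will cut $\Sigma$ in two. On one piece $\rho$ will still have infinite image. On the other it will already have the same commutant as on $\Sigma$, which removes the freedom to conjugate.

\subsection{Linear algebra preliminaries}
The first proof uses a rank argument like that of Kionke--Schesler \cite{KS23}.

\begin{proposition}\label{chain}
Let $X_1,\dots,X_k$ be subsets of $\mathrm{End}(\C^r)$, and let $A_j$ be the commutant of $X_1\cup\dots\cup X_j$. If
\[
\mathrm{End}(\C^r)=A_0\supsetneq A_1\supsetneq\dots\supsetneq A_k,
\]
then $k\leq 2r-2$.
\end{proposition}

\begin{proof}
Choose $x_j\in X_j$ and $z_j\in A_{j-1}$ which do not commute. For a vector $v$ and a covector $w$, set $\omega(x,z)=w((xz-zx)v)$. Then $\omega(x_i,z_j)=0$ for $i<j$. For general $v$ and $w$, all the numbers $\omega(x_j,z_j)$ are non-zero. So $\omega$ has rank at least $k$.

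On the other hand, $\omega$ is the pull-back of the standard symplectic form on $(\C^r)^*\oplus\C^r$ under $x\mapsto(w\circ x,xv)$. This map takes values in the hyperplane $\{(\alpha,u):\alpha(v)=w(u)\}$, on which the symplectic form has rank $2r-2$.
\end{proof}

The second uses Helly's theorem in the manner of Farb \cite{Far09}.

\begin{proposition}\label{helly}
Let $G\subset\GL_r(\C)$ be generated by subgroups $G_1,\dots,G_m$, where $m\geq 2r$. If any $m-1$ of them generate a finite group, then $G$ is finite.
\end{proposition}

\begin{proof}
Write $G_I$ for the group generated by the $G_i$ with $i\in I$. By Proposition \ref{chain}, there is $I$ with $|I|\leq 2r-2$ such that $G_I$ and $G$ have the same commutant. Let $h$ be a positive Hermitian form invariant under $G_I$.

For each $j$, the group $G_{I\cup\{j\}}$ is finite, so it preserves a positive form $h'$. Write $h(u,v)=h'(Tu,v)$. The operator $T$ commutes with $G_I$, hence with $G_j$, and so $G_j$ preserves $h$. Thus $G$ is unitary. The same argument applies to its $\mathrm{Aut}(\C)$-conjugates.

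Now embed the field of matrix entries in a $p$-adic field. The Bruhat--Tits building of $\mathrm{PGL}_r$ is a CAT(0) complex of dimension $r-1$. The fixed sets of the $G_i$ are closed and convex. Any $r$ of them meet, because $r<m$ and a finite group has a fixed point. By Helly's theorem, they all meet. As $G$ is generated by elements of finite order, its determinants are roots of unity, and so $G$ is bounded. We conclude by Proposition \ref{kronecker}.
\end{proof}

\subsection{Moving handles}
Suppose $\Sigma$ has genus $m\geq 1$ and $*\in\partial\Sigma$. A \emph{geometric basis} of $\pi=\pi_1(\Sigma,*)$ is the image under a mapping class of a standard free basis
\[
(a_1,b_1,\dots,a_m,b_m,c_1,\dots,c_l).
\]
Here the $c_j$ go around the other boundary components. The boundary loop through $*$ is $d_1\cdots d_mc_1\cdots c_l$, where $d_i=[a_i,b_i]$. By the Dehn--Nielsen theorem \cite[\S 5.7]{ZVC80}, any change of free basis which preserves this product and the conjugacy class of each $c_j$ yields another geometric basis.

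We call $H_i=\langle a_i,b_i\rangle$ the $i$-th \emph{handle}, and we set $u_i=d_1\cdots d_{i-1}$.

\begin{proposition}\label{spread}
For every proper subgroup $K<\pi$, there is a geometric basis such that no $u_iH_iu_i^{-1}$ is contained in $K$.
\end{proposition}

\begin{proof}
We first find a basis in which no $H_i$ lies in $K$. Choose a basis with as few handles in $K$ as possible, and suppose that this number is not zero.

Assume that all the handles lie in $K$. Let $j$ be the least index with $c_j\notin K$, and put $e=b_m^{-1}c_1\cdots c_j\notin K$. Replace $a_m$ by $a_me^{-1}$, and conjugate $b_m,c_1,\dots,c_j$ by $e$. This preserves $a_mb_ma_m^{-1}$ and $e$, so the new basis is geometric. Its last handle does not lie in $K$, which is a contradiction.

Assume instead that some handle does not lie in $K$. We may replace $(H_i,H_{i+1})$ by $(H_{i+1},d_{i+1}^{-1}H_id_{i+1})$. When $H_{i+1}\subset K$, this does not change the number of handles in $K$. So we can arrange that $H_1\subset K$. There is then an $i$ with $H_i\subset K$ and $H_{i+1}\not\subset K$.

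Denote the generators of these two handles by $(a,b)$ and $(a',b')$. Replacing $a'$ by $a'b'$ if necessary, we have $a'\notin K$. Put $e=b^{-1}a'\notin K$, and pass to the generators
\[
(ae^{-1},\ ebe^{-1}),\qquad (ea'e^{-1},\ b'e^{-1}).
\]
This preserves each of the three factors in
\[
[a,b][a',b']=(aba^{-1})\cdot e\cdot(b'a'^{-1}b'^{-1}),
\]
so the new basis is geometric. Neither $ae^{-1}$ nor $ea'e^{-1}=b^{-1}a'b$ lies in $K$. This again contradicts our choice.

So no $H_i$ lies in $K$. To finish, put $v_i=d_{i+1}\cdots d_m$, and list the handles $v_i^{-1}H_iv_i$ in the order $i=m,\dots,1$. This is a geometric basis. The product of the commutators preceding $v_i^{-1}H_iv_i$ is $v_i$, so it has the required property.
\end{proof}

\subsection{The linear bound}

\begin{proof}[Proof of Theorem \ref{main}]
For $r\leq 2$ we have $4r-3\geq r^2$, and the statement is contained in \cite[Theorem 1.2.1]{LL24a}. Let $r\geq 3$, and suppose that $\rho$ has infinite image. If $\Sigma$ is closed, remove a disk. The restriction of $\rho$ is canonical and has the same image, so we may assume $*\in\partial\Sigma$.

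Given a geometric basis, let $A_k$ be the commutant of $\rho(H_1)\cup\dots\cup\rho(H_k)$. Let $\pi^{(k)}$ be the group generated by $H_{k+1},\dots,H_g$ and the $c_j$. It is the fundamental group of a subsurface $\Sigma^{(k)}$ of genus $g-k$, based on its boundary. The group $\Mod(\Sigma^{(k)})$ fixes $H_1,\dots,H_k$ pointwise.

Choose the basis and $k$, with $k$ as large as possible, so that
\begin{equation}\label{invariant}
A_0\supsetneq A_1\supsetneq\dots\supsetneq A_k\quad\text{and}\quad\rho(\pi^{(k)})\text{ is infinite}.
\end{equation}
The value $k=0$ qualifies, and $k\leq 2r-2$ by Proposition \ref{chain}.

We claim that $A_k$ commutes with the whole image of $\rho$. If not, then
\[
K=\{\gamma\in\pi^{(k)}:\rho(\gamma)\text{ commutes with }A_k\}
\]
is a proper subgroup of $\pi^{(k)}$. Also, the chain in \eqref{invariant} can be extended by the commutant of the image of $\rho$. So $k\leq 2r-3$, and $\Sigma^{(k)}$ has genus $m\geq 2r$.

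Apply Proposition \ref{spread} to $\Sigma^{(k)}$ and $K$. Call the resulting handles $H'_1,\dots,H'_m$, and the corresponding products of commutators $u'_i$. Let $G_i$ be generated by the images of $H'_i$ and of the boundary generators $c'_j$ of this basis. The $G_i$ generate the infinite group $\rho(\pi^{(k)})$. By Proposition \ref{helly}, there is an index $i$ such that the $G_j$ with $j\neq i$ generate an infinite group.

Move the $i$-th handle to the front, leaving the others unchanged. We obtain a geometric basis of $\pi^{(k)}$ with handles
\[
u'_iH'_i(u'_i)^{-1},\ H'_1,\dots,H'_{i-1},\ H'_{i+1},\dots,H'_m.
\]
Its first handle does not lie in $K$. Together with $H_1,\dots,H_k$, it therefore satisfies \eqref{invariant} with $k+1$ in place of $k$. This contradiction proves the claim.

Since $\rho$ is canonical, a finite index subgroup of $\Mod(\Sigma^{(k)})$ fixes its conjugacy class. For $\phi$ in this subgroup, write $\rho\circ\phi=z\rho z^{-1}$. As $\phi$ fixes $H_1,\dots,H_k$, we have $z\in A_k$. By the claim, $\rho\circ\phi=\rho$.

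So the homomorphism $\rho|_{\pi^{(k)}}$ has finite orbit under $\Mod(\Sigma^{(k)})$. The genus of $\Sigma^{(k)}$ is at least $2r-1\geq 5$. By Theorem \ref{framed}, $\rho(\pi^{(k)})$ is finite, contrary to \eqref{invariant}.
\end{proof}

\subsection{Local systems of geometric origin}
We call a pointed curve \emph{very general} if its moduli point lies in no proper subvariety defined over $\overline{\Q}$. A local system $\mathbb{L}$ on $C^\circ=C\setminus\{x_1,\dots,x_n\}$ is \emph{of geometric origin} if, on a dense Zariski open set $V\subset C^\circ$, it is a direct summand of $\mathbb{H}=R^if_*\C$ for a smooth proper morphism $f$ to $V$.

\begin{proof}[Proof of Corollary \ref{geometric}]
We show, as in \cite{LL24a}, that $\mathbb{L}$ is canonical. Spread out the pointed curve, the set $V$ and the morphism $f$ over a smooth connected variety $S$ defined over $\overline{\Q}$. Shrink $S$ so that the family of open curves is a fiber bundle. Since the pointed curve is very general, $S\rightarrow\mathcal{M}_{g,n}$ is dominant. Hence the image of $\pi_1(S)$ has finite index in $\Mod_{g,n}$.

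The local system $\mathbb{H}$ extends to the total space, so $\pi_1(S)$ fixes its isomorphism class. It permutes the finitely many isomorphism classes of direct summands of $\mathbb{H}$. As $\pi_1(V)\rightarrow\pi_1(C^\circ)$ is surjective, $\mathbb{L}$ is canonical, and Theorem \ref{main} applies.

Finally, the first cohomology of an abelian scheme of relative dimension $h$ has rank $2h$. If its monodromy is finite, then the abelian scheme is isotrivial.
\end{proof}

\begin{thebibliography}{BGMW22}

\bibitem[AC87]{AC87} E. Arbarello and M. Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology 26 (1987).

\bibitem[BGMW22]{BGMW22} I. Biswas, S. Gupta, M. Mj and J. P. Whang, \emph{Surface group representations in $\mathrm{SL}_2(\C)$ with finite mapping class orbits}, Geom. Topol. 26 (2022).

\bibitem[BHH16]{BHH16} I. Biswas, V. Heu and J. Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, Math. Ann. 366 (2016).

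\bibitem[BKMS18]{BKMS18} I. Biswas, T. Koberda, M. Mj and R. Santharoubane, \emph{Representations of surface groups with finite mapping class group orbits}, New York J. Math. 24 (2018).

\bibitem[BKT13]{BKT13} Y. Brunebarbe, B. Klingler and B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. 162 (2013).

\bibitem[Bri10]{Bri10} M. Bridson, \emph{Semisimple actions of mapping class groups on CAT(0) spaces}, in Geometry of Riemann surfaces, London Math. Soc. Lecture Note Ser. 368, 2010.

\bibitem[CKS86]{CKS86} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).

\bibitem[EF21]{EF21} P. Eyssidieux and L. Funar, \emph{Orbifold K\"ahler groups related to mapping class groups}, preprint, 2021.

\bibitem[Eys04]{Eys04} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).

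\bibitem[Far09]{Far09} B. Farb, \emph{Group actions and Helly's theorem}, Adv. Math. 222 (2009).

\bibitem[FF19]{FF19} O. Fujino and T. Fujisawa, \emph{On semipositivity theorems}, Math. Res. Lett. 26 (2019).

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[GKM02]{GKM02} A. Gibney, S. Keel and I. Morrison, \emph{Towards the ample cone of $\overline{M}_{g,n}$}, J. Amer. Math. Soc. 15 (2002).

\bibitem[GS92]{GS92} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem[Kee99]{Kee99} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KS16]{KS16} T. Koberda and R. Santharoubane, \emph{Quotients of surface groups and homology of finite covers via quantum representations}, Invent. Math. 206 (2016).

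\bibitem[KS23]{KS23} S. Kionke and E. Schesler, \emph{On representations of direct products and the bounded generation property of branch groups}, Arch. Math. 120 (2023).

\bibitem[LL24a]{LL24a} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).

\bibitem[LL24b]{LL24b} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).

\bibitem[Moc06]{Moc06} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).

\bibitem[PW13]{PW13} A. Putman and B. Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. 88 (2013).

\bibitem[San18]{San18} A. Sanders, \emph{The pre-symplectic geometry of opers and the holonomy map}, arXiv:1804.04716.

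\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sim92]{Sim92} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[ZVC80]{ZVC80} H. Zieschang, E. Vogt and H.-D. Coldewey, \emph{Surfaces and planar discontinuous groups}, Lecture Notes in Math. 835, Springer, 1980.

\end{thebibliography}

\end{document}
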